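\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Paragraph}[Theorem]{}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{Theorem}

\title[On forced blow ups in arbitrary characteristic]{On forced blow ups and the persistence of isolated singularities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

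\begin{document}

\begin{abstract}
We study sequences of point blow ups in which the point is, at every step, the only permissible center. An infinite sequence of this kind would be a counterexample to resolution by permissible blow ups, and Hauser and Perlega left open whether one exists in positive characteristic. We prove that none exists over a point with perfect residue field, in any dimension and any characteristic, mixed characteristic included. Moreover, every such sequence splits into boundedly many pieces, each following a regular curve, with a bound that depends only on the dimension and the multiplicity. As an application, an isolated singularity of a variety over a perfect field cannot remain an isolated singularity along an infinite sequence of point blow ups.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction and statement of main results}
\section*{Introduction}

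This paper has two aims. The first is to construct a substitute for hypersurfaces of maximal contact, which works in every characteristic as long as the exceptional multiplicities are small. The second is to use it to prove a termination theorem for the resolution process in arbitrary dimension.

\medskip
\noindent{\bf Two problems on point blow ups.}

\begin{Paragraph}\label{Problem1}{\bf Problem 1. On forced cycles.}
In characteristic zero, resolution proceeds by induction on the dimension, through hypersurfaces of maximal contact \cite{H64}. In characteristic $p>0$ these need not exist \cite{Na}, \cite[\S14]{CJS}. Bravo, Garcia-Escamilla and Villamayor showed that, already for a plane cusp in characteristic two, the locus of maximal multiplicity has no representation in fewer variables \cite[\S11]{BGV}. The residual order, which drives the induction in characteristic zero, may increase under blow up \cite{Moh}. Hauser and Perlega even made it tend to infinity along a cycle of point blow ups \cite{HP}.

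Their cycles do not contradict resolution, because larger centers are also permissible. They leave open whether there is a cycle in which the point centers are {\em forced}, for instance because the singularities are isolated. As they observe, such an example would disprove resolution of singularities in positive characteristic, in its form with permissible centers.
\end{Paragraph}

\begin{Paragraph}\label{Problem2}{\bf Problem 2. On isolated singularities.}
Blow up the isolated singular points of a variety, then those of the resulting variety, and continue in this way. Does the process stop? For curves this is classical, and in characteristic zero it follows from Hironaka's theorem.
\end{Paragraph}

\begin{Paragraph}\label{Pairs}{\bf The language of pairs.}
Let $V$ be a regular scheme. A {\em pair} $(J,b)$ consists of a sheaf of ideals $J$ and an integer $b\geq1$, and $\Sing(J,b)$ is the set of points where $J$ has order at least $b$. Adding a set $E$ of regular hypersurfaces with normal crossings, we get a {\em basic object}. A center is {\em permissible} if it is regular, lies in $\Sing(J,b)$, and has normal crossings with $E$. Under the blow up at such a center, $J$ is pulled back and divided by the $b$-th power of the exceptional ideal, and the exceptional divisor is added to $E$. A {\em resolution} is a finite sequence of such blow ups that makes $\Sing(J,b)$ empty. Up to integral closure every Rees algebra comes from a pair \cite[\S\S1--2]{BGV}, so what follows applies to Rees algebras as well.

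Call $\xi\in\Sing(J,b)$ {\em forced} if, locally at $\xi$, no permissible center through $\xi$ has positive dimension. Isolated points of $\Sing(J,b)$ are forced. A {\em forced sequence} is a sequence of forced points $\xi_0,\xi_1,\ldots$, each a closed point of the exceptional divisor of the blow up at the previous one. A resolution has to blow up all these points in turn, so a basic object with an infinite forced sequence has no resolution.
\end{Paragraph}

Our main result is the following.

\begin{quote}
{\bf Theorems \ref{Bound} and \ref{Finite}.} {\em Let $\mathcal O_{V,\xi_0}$ be an excellent regular local ring of dimension $n\geq1$ with perfect residue field. Then every forced sequence starting at $\xi_0$ is finite. Moreover, it splits into at most
$$n!\,(5N)^{n-1},\qquad N=\lcm(1,2,\ldots,b),$$
consecutive pieces, each consisting of points that lie on the successive strict transforms of a regular curve.}
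\end{quote}

Thus, regarding Problem \ref{Problem1}, there are no forced cycles at closed points of varieties over perfect fields, nor at closed points of regular schemes of finite type over $\mathbb Z$. The bound depends neither on $J$ nor on the characteristic, and we know of no reference for it even in characteristic zero. Regarding Problem \ref{Problem2}, the process stops for every variety over a perfect field (Corollary \ref{Global}).

We do not prove resolution of singularities. The theorem produces centers of positive dimension, but it does not control what happens when they are blown up. Nor does it cover forced sequences with infinitely many inseparable residue field extensions, which can only lie over points with imperfect residue field (see \ref{Inseparable}).

\medskip
\noindent{\bf Earlier work.}

\medskip
The closest results that we know in positive characteristic assume low dimension in some form. The Key Theorems of Cossart, Jannsen and Saito \cite[\S5]{CJS} exclude infinite chains of near points over an isolated singularity when the geometric dimension of the directrix is at most two. They also allow curves as centers, and imperfect residue fields. These authors name the lack of good invariants beyond that range as one of two main obstructions in higher dimension. Cossart and Piltant \cite{CP} reduce the multiplicity by permissible blow ups for three-dimensional purely inseparable and Artin--Schreier coverings of degree $p$. In arbitrary dimension, Bravo and Villamayor \cite{BrV} bring an elimination algebra to monomial form, but the singular locus of that algebra may be larger than the one to be resolved.

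Resolution in all dimensions has been announced in preprints, among them \cite{Hu} and \cite{Ti}. We have not verified these and do not use them. The strong form announced in \cite{Ti} would imply Theorem \ref{HS}\,(i) below.

\medskip
\noindent{\bf The role of the exceptional divisors.}

\medskip
We do not look for one regular subscheme whose strict transforms contain all the points $\xi_k$. We take a new subscheme at each step, and ask only that it agree with the strict transform of the previous one {\em on each exceptional divisor}. We call this a {\em chain}. In a forced sequence the normalized exceptional multiplicities are less than $1$, since otherwise a larger center appears. In that range, the leading part of the coefficient ideal along an exceptional divisor does not see the difference between the two subschemes. This is enough to run the induction.

Most of the ingredients are classical. The directrix and the number $\delta$ are Hironaka's \cite{H64}, \cite{H67}. The splitting of a coefficient ideal into a monomial and a residual part, and the treatment of old divisors, come from constructive resolution \cite{Vi}, \cite{BM}. First order approximations to maximal contact are the approximate manifolds of \cite{Cu}. For purely inseparable equations, it is known that the residual order can only increase when the new exceptional multiplicity is an integer \cite{Moh}, \cite{HP2}, and this suggested our approach. What we add is the notion of a chain, and an induction on its codimension in which the weight $b$ never changes.

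\medskip
Section \ref{Prelim} fixes notation, and the main theorems are stated in Section \ref{Main}. Chains are introduced in Section \ref{Chains} and their coefficient ideals in Section \ref{Coeff}. The proofs occupy Sections \ref{ProofBound} and \ref{ProofFinite}. Part \ref{Applications} contains the applications, and examples that delimit the results.

\section{Sequences of points and initial forms}\label{Prelim}

An ideal $I$ of a regular local ring is {\em regular} if it is generated by part of a regular system of parameters. A set of elements is {\em transversal} to $I$ if, together with a minimal set of generators of $I$, it is part of a regular system of parameters. We write $\ord$ for the order at the maximal ideal, and $\ord_x$ for the order along a parameter $x$.

\begin{Paragraph}\label{Sequences}{\bf Sequences of points.}
Throughout, $R_0\subset R_1\subset\cdots$ is a finite or infinite sequence of regular local rings of dimension $n\geq 1$, with maximal ideals $\m_k$, residue fields $\kappa_k$ and closed points $\xi_k$. Each $R_{k+1}$ is the local ring of the blow up of $\m_k$ at a closed point of the exceptional divisor. {\em Until \ref{Inseparable} we assume that all the extensions $\kappa_{k+1}/\kappa_k$ are separable.} This is automatic if $\kappa_0$ is perfect.

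When a step $R_k\subset R_{k+1}$ is fixed, $u\in\m_k$ denotes a generator of $\m_kR_{k+1}$. We write $x'=x/u$ for $x\in\m_k$, and $I'=u^{-1}IR_{k+1}$ for a regular ideal $I$. If $x_1,\ldots,x_r$ is part of a regular system of parameters of $R_k$, then $u$ and those $x_i'$ that lie in $\m_{k+1}$ are part of one of $R_{k+1}$.

We are given a basic object on $R_0$, with ideal $J_0$ and weight $b$. We assume that $J_k\subset\m_k^b$ for all $k$, where $J_{k+1}=u^{-b}J_kR_{k+1}$. We write $E_k$ for the set of components of the boundary that pass through $\xi_k$, and identify each with a local equation. So $E_{k+1}$ consists of $u$ and of those $x'$, with $x\in E_k$, that lie in $\m_{k+1}$.

An {\em interval} $\Lambda$ is a set of consecutive indices. For $k\in\Lambda$, let $E_k^\Lambda\subset E_k$ be the set of components {\em created in $\Lambda$}, that is, by blowing up some $\xi_j$ with $j\in\Lambda$ and $j<k$. Finally, $N=\lcm(1,\ldots,b)$.
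\end{Paragraph}

\begin{Paragraph}\label{Expansions}{\bf Monomial expansions.}
Let $R$ be a regular local ring with regular parameters $y_1,\ldots,y_n$. Every element of $R$ is a finite sum of unit multiples of pairwise distinct monomials in the $y_i$ \cite[Proposition 2.1]{CP}. We call such a sum a {\em monomial expansion}. A non-empty one is not zero, since its terms of lowest degree are linearly independent in $\gr R$.

Give positive weights to $y_1,\ldots,y_r$, and let $Q=(y_1,\ldots,y_r)$. The ideals generated by the monomials in $y_1,\ldots,y_r$ of weight at least $\lambda$ form a filtration. Its graded ring is the polynomial ring $(R/Q)[Y_1,\ldots,Y_r]$ (see \cite{H67}, \cite[\S2]{CP}). The weight of an element is the least weight of a term of any monomial expansion. Indeed, the terms of least weight give coefficients that are non-empty monomial expansions in $R/Q$.
\end{Paragraph}

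\begin{Paragraph}\label{Directrix}{\bf The directrix.}
Let $\mathcal F$ be a vector space of forms of degree $e\geq1$ over a field $\kappa$. There is a smallest space $D$ of linear forms with $\mathcal F\subset\kappa[D]$, because $\kappa[D_1]\cap\kappa[D_2]=\kappa[D_1\cap D_2]$. By uniqueness and Galois descent, $D$ commutes with separable algebraic extensions of $\kappa$.

If $K$ is an ideal of order at least $e$ in a regular local ring $S$, let $\In_eK$ be its image in the degree $e$ part of $\gr S$. We write $D(K,e)$ for the corresponding space of linear forms, and $\tau(K,e)$ for its dimension.
\end{Paragraph}

The next lemma is well known. It is where separability enters.

\begin{Lemma}\label{Near}
Let $S\subset S'$ be a step as in \ref{Sequences}, and let $K\subset S$ have order at least $e$. Let $\overline K$ be the image of $u^{-e}KS'$ in $S'/(u)$.
\begin{enumerate}
\item[(i)] If $\ord K=e$, then $\ord\overline K\leq e$.
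\item[(ii)] Suppose that $\ord\overline K\geq e\geq 1$, and let $w=(w_1,\ldots,w_s)$ lift a basis $W$ of $D(K,e)$. Then $u,w'$ is part of a regular system of parameters of $S'$, and $\overline K\subset(w')^e$. If $W'$ denotes the initial forms of $w'$, then $\In_e\overline K$ is spanned by the $F(W')$ with $F(W)\in\In_eK$, and $D(\overline K,e)=\langle W'\rangle$.
\end{enumerate}
\end{Lemma}

\noindent{\em Proof:} The ring $S'/(u)$ is the local ring of $\Proj(\gr S)$ at a closed point $\xi'$. The ideal $\overline K$ is generated by the quotients $F/U^e$, where $F\in\In_eK$ and $U$ is the initial form of $u$. Extend scalars to a separable closure and choose a point over $\xi'$. Orders do not change, and the point is now rational, say $(1:0:\cdots:0)$. A non-zero form of degree $e$ has order at most $e$ there, with equality exactly when it does not involve the first variable.

This proves (i), and shows in case (ii) that $D(K,e)$ vanishes at $\xi'$. Hence the $w_j'$ lie in the maximal ideal of $S'$. Since $F(W)/U^e=F(w')$ in $S'/(u)$, the remaining claims follow from \ref{Sequences} and \ref{Directrix}. \qed

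\section{Forced sequences and Main Theorem}\label{Main}

\begin{Definition}
The point $\xi_k$ is {\em forced} if there is no regular ideal $P\neq\m_k$ of $R_k$ such that $J_k\subset P^b$ and $V(P)$ has normal crossings with $E_k$.
\end{Definition}

\begin{Definition}
An interval $\Lambda$ is {\em straight} if, for all $k\in\Lambda$, the fields $\kappa_k$ coincide and $E_k^\Lambda$ has at most one element.
\end{Definition}

The points of a straight interval lie on the successive strict transforms of a regular curve, which is a formal curve if the interval is infinite (see \ref{FormalCurve}).

\begin{Theorem}\label{Bound}{\bf Uniform bound.}
In the setting of \ref{Sequences}, suppose that all the points $\xi_k$ are forced. Then the set of indices is a disjoint union of at most $n!\,(5N)^{n-1}$ straight intervals.
\end{Theorem}

\begin{Theorem}\label{Finite}{\bf Finiteness.}
In the setting of \ref{Sequences}, suppose that $R_0$ is excellent and that the sequence is infinite. Then infinitely many of the points $\xi_k$ lie on a permissible center of positive dimension.
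\end{Theorem}

\noindent{\bf On the strategy of the proof.} We start from the chain of codimension zero, and cut the sequence into boundedly many intervals that carry chains of larger codimension. New equations come from the directrix of a residual ideal (Proposition \ref{Enlarge}), whose order does not increase (Proposition \ref{Residual}). Once the residual ideal is trivial, the sequence can stay forced for fewer than $N$ steps. An interval that carries a chain of codimension $n-1$ is straight. Theorem \ref{Finite} then reduces to the case of a sequence that follows a formal curve.

\section{Chains and their enlargement}\label{Chains}

\begin{Definition}\label{DefChain}
A {\em chain of codimension $t$} on an interval $\Lambda$ is a family of regular ideals $I_k\subset R_k$ of height $t$, for $k\in\Lambda$, such that $E_k^\Lambda$ is transversal to $I_k$ and
\begin{equation}\label{ChainEq}
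I_{k+1}+(x)=I_k'+(x)\qquad\text{for all }x\in E_{k+1}^\Lambda
\end{equation}
whenever $k,k+1\in\Lambda$.
\end{Definition}

Taking $x=u$ shows that $I_k'$ is a proper ideal. So it is regular of height $t$, and $E^\Lambda_{k+1}$ is transversal to it. We set
$$S_k=R_k/I_k,\qquad S_k'=R_{k+1}/I_k'.$$
Then $S_k\subset S_k'$ is a step as in \ref{Sequences}. The rings $S_k'$ and $S_{k+1}$ are in general different quotients of $R_{k+1}$, but $S_k'/(x)=S_{k+1}/(x)$ for each $x\in E_{k+1}^\Lambda$. The zero ideals form a chain, and a chain restricts to a chain on any subinterval.

\begin{Proposition}\label{Enlarge}
Let $(I_k)$ be a chain of codimension $t$ on $\Lambda$, let $e\geq1$, and let $K_k\subset S_k$ be ideals of order at least $e$. Assume that, whenever $k,k+1\in\Lambda$ and $x\in E_{k+1}^\Lambda$,
\begin{equation}\label{Compatible}
K_{k+1}\ \text{ and }\ u^{-e}K_kS_k'\ \text{ have the same image in }S_{k+1}/(x).
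\end{equation}
Then $\tau(K_k,e)$ is a non-decreasing function of $k$. If it is constant, equal to $s$, then $\Lambda$ carries a chain of codimension $t+s$.
\end{Proposition}

\noindent{\em Proof:} Write $D_k=D(K_k,e)$. Fix $k$ with $k,k+1\in\Lambda$, and let $w$ be a tuple in $R_k$ that lifts a basis $W$ of $D_k$. By (\ref{Compatible}) with $x=u$, Lemma \ref{Near}\,(ii) applies to $K_k$. Let $W',U$ be the initial forms of $w',u$ in $\gr S_{k+1}$; they are linearly independent. Setting $U=0$ in $\In_eK_{k+1}$ gives the span of the forms $F(W')$ with $F(W)\in\In_eK_k$. So the image of $D_{k+1}$ modulo $U$ contains $\langle W'\rangle$, and $\dim D_{k+1}\geq\dim D_k$. If the dimensions are equal, then
\begin{equation}\label{NewBasis}
D_{k+1}=\langle W_1'+c_1U,\ldots,W'_s+c_sU\rangle\quad\text{for some }c_j\in\kappa_{k+1}.
\end{equation}

Assume now that $\dim D_k=s$ for all $k$. We construct $s$-tuples $w^{(k)}$ in $R_k$, by induction on $k$, such that:
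\begin{enumerate}
\item[(a)] $w^{(k)}$ lifts a basis of $D_k$;
\item[(b)] $E_k^\Lambda$ is transversal to the regular ideal $I_k^+=I_k+(w^{(k)})$;
\item[(c)] for each $x\in E_k^\Lambda$, the image of $K_k$ in $S_k/(x)$ lies in $(w^{(k)})^e$.
\end{enumerate}
At the first index $E_k^\Lambda$ is empty, and any lift will do.

Suppose that $w=w^{(k)}$ is given. The ideal $(I_k^+)'=I_k'+(w')$ is proper, so by (b) the set $E_{k+1}^\Lambda$ is transversal to it. Since $I_{k+1}+(u)=I_k'+(u)$, the initial forms of $w'$ and of the elements of $E_{k+1}^\Lambda$ are linearly independent in $\gr S_{k+1}$. Also, for each $x\in E^\Lambda_{k+1}$,
\begin{equation}\label{Inside}
\text{the image of $K_{k+1}$ in $S_{k+1}/(x)$ lies in $(w')^e$.}
\end{equation}
For $x=u$ this is Lemma \ref{Near}\,(ii). For $x\neq u$ it follows from (c) and (\ref{Compatible}), on dividing by $u^e$ in the domain $S_k'/(x)$. We distinguish two cases.

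\medskip
\noindent{\bf Case 1:} $E_{k+1}^\Lambda=\{u\}$. Put $w_j^{(k+1)}=w_j'+\tilde c_ju$, where $\tilde c_j\in R_{k+1}$ lifts the constant $c_j$ of (\ref{NewBasis}).

\medskip
\noindent{\bf Case 2:} $E_{k+1}^\Lambda$ contains some $x\neq u$, with initial form $X$. By (\ref{NewBasis}), the elements of $\In_eK_{k+1}$ are polynomials in $W'$ and $U$. As $W',U,X$ are independent, they do not change on setting $X=0$. By (\ref{Inside}) they are therefore polynomials in $W'$ alone. Hence $D_{k+1}\subset\langle W'\rangle$, and all the $c_j$ vanish. Put $w^{(k+1)}=w'$.

\medskip
In both cases (a) holds at $k+1$, and $w^{(k+1)}\equiv w'$ modulo each $x\in E_{k+1}^\Lambda$. So (b) follows from the independence noted above, and (c) from (\ref{Inside}). Finally
$$I_{k+1}^++(x)=I_k'+(w')+(x)=(I_k^+)'+(x)$$
for each such $x$. Thus $(I_k^+)$ is a chain of codimension $t+s$. \qed

\section{Coefficient ideals along a chain}\label{Coeff}

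\begin{Paragraph}\label{Presentations}{\bf Presentations.}
Let $(R,\m)$ be a regular local ring with residue field $\kappa$, let $I=(z_1,\ldots,z_t)$ be a regular ideal of height $t$, and let $J\subset\m^b$. A {\em presentation} of $J$ along $I$ is a finite set of generators $f$ of $J$, each written as
$$f=\sum_{|A|<b}f_Az^A+g,\qquad f_A\in R,\quad g\in I^b.$$
Let $C^{(j)}\subset R/I$ be the ideal generated by all the $f_A$ with $|A|=j$. The {\em coefficient ideal} of the presentation is
$$C=\sum_{j=0}^{b-1}\bigl(C^{(j)}\bigr)^{N/(b-j)}\subset R/I.$$
It depends on the presentation.

Complete $z$ to a regular system of parameters $(z,y)$. A presentation is {\em monomial} if it comes from monomial expansions $f=\sum c_{AB}z^Ay^B$, with $f_A=\sum_Bc_{AB}y^B$. In that case, by \ref{Expansions},
\begin{equation}\label{Delta}
\delta:=\frac{\ord C}{N}=\min\frac{|B|}{b-|A|},\qquad
\frac{\ord_xC}{N}=\min\frac{B_x}{b-|A|}.
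\end{equation}
Here $x$ is any one of the parameters $y$, and $B_x$ is its exponent in $y^B$. The minima run over the terms with $|A|<b$, and are $\infty$ if there are none. Note that $\delta\geq1$, and that $\delta>1$ if and only if $\In_bJ\subset\kappa[Z]$, where $Z$ denotes the initial forms of $z$.
\end{Paragraph}

\begin{Paragraph}\label{Transform}{\bf Transforms of presentations.}
Consider a step $R\subset R'$ for which $I'$ is proper, and a monomial presentation of $J$. Dividing by $u^b$ gives a presentation of $u^{-b}JR'$ along $I'$, in general not monomial. Its coefficients are $f_A'=u^{|A|-b}f_A$, and its coefficient ideal is $u^{-N}C\cdot(R'/I')$. By (\ref{Delta}),
\begin{equation}\label{OrderU}
\ord_uf_A'\geq(b-|A|)(\delta-1).
\end{equation}
In particular, if $\delta\geq2$ then $u^{-b}JR'\subset\bigl(I'+(u)\bigr)^b$.
\end{Paragraph}

The following lemma replaces the invariance of coefficient ideals in characteristic zero. The hypothesis $a<1$ is essential.

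\begin{Lemma}\label{Invariance}
Let $I$ and $\tilde I$ be regular ideals of $R$, and let $x$ be transversal to both, with $Q:=I+(x)=\tilde I+(x)$. Let $0<a<1$. Suppose that $J$ has a presentation along $I$, with coefficient ideal $C$, such that
$$\ord_xf_A\geq(b-|A|)a\ \text{ for all $f$ and $A$},\qquad\text{and}\qquad\ord_xC=Na.$$
Let $\tilde C$ be the coefficient ideal of a monomial presentation of $J$ along $\tilde I$, for parameters $(\tilde z,y)$ with $x$ among the $y$. Then $\ord_x\tilde C=Na$, and $x^{-Na}C$ and $x^{-Na}\tilde C$ have the same image in $R/Q$.
\end{Lemma}

\noindent{\em Proof:} Consider the filtration
$$\mathcal W^\lambda=\sum_{aj+l\geq\lambda}x^lQ^j.$$
Since $a<1$, it is the filtration of \ref{Expansions} that gives weight $a$ to the $z_i$ and weight $1$ to $x$. For the same reason it is the one that gives weight $a$ to the $\tilde z_i$ and weight $1$ to $x$. Its graded ring is $(R/Q)[Z,X]=(R/Q)[\tilde Z,X]$. We have $\tilde z=Lz+xh$, with $L$ an invertible matrix over $R$ and $h\in R^t$. The term $xh$ has weight at least $1>a$. So $\tilde Z=LZ$.

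By hypothesis $J\subset\mathcal W^{ba}$. The class of $f\in J$ in degree $ba$ has the form
$$\sum_{|A|\leq b}\phi_A\,Z^AX^{(b-|A|)a},\qquad\phi_A\in R/Q,$$
where $\phi_A=0$ unless $(b-|A|)a$ is an integer. Let $\Phi_j\subset R/Q$ be the ideal generated by the $\phi_A$ with $|A|=j$, as $f$ runs through $J$. It suffices to let $f$ run through generators of $J$. Since $\tilde Z=LZ$, the ideal $\Phi_j$ is the same for $z$ and for $\tilde z$.

In the first presentation, for $|A|<b$ and $(b-|A|)a$ an integer, $\phi_A$ is the class of $f_A/x^{(b-|A|)a}$. If $(b-j)a$ is not an integer, then $x^{-Na}(C^{(j)})^{N/(b-j)}$ is divisible by $x$. So the image of $x^{-Na}C$ in $R/Q$ is
$$\Phi:=\sum_{j<b}\Phi_j^{N/(b-j)},$$
and $\Phi\neq0$ because $\ord_xC=Na$.

Now take the monomial presentation along $\tilde I$. By \ref{Expansions}, every term has weight at least $ba$, so its coefficients also satisfy $\ord_xf_A\geq(b-|A|)a$. The same computation shows that $\tilde C\subset(x^{Na})$, and that $x^{-Na}\tilde C$ has image $\Phi$. Since $\Phi\neq0$, we get $\ord_x\tilde C=Na$. \qed

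\begin{Paragraph}\label{Choice}{\bf Residual ideals.}
Let $(I_k)$ be a chain on $\Lambda$. For each $k\in\Lambda$ choose regular parameters $(z,y)$ of $R_k$, with $z$ generating $I_k$ and with $E_k^\Lambda$ among the $y$. Choose also a monomial presentation of $J_k$. Let $C_k\subset S_k$ be its coefficient ideal, and let $\delta_k=\ord C_k/N$. If a divisor $x$ is created by blowing up $\xi_j$, with $j\in\Lambda$, we set $a_x=\delta_j-1$, and we keep this number for the strict transforms of $x$.
\end{Paragraph}

\begin{Proposition}\label{Residual}
With the notation of \ref{Choice}, assume that $1<\delta_k<2$ for all $k\in\Lambda$.
\begin{enumerate}
\item[(i)] We have $\ord_xC_k=Na_x$ for $x\in E_k^\Lambda$. So
$$C_k=\Bigl(\prod_{x\in E_k^\Lambda}x^{Na_x}\Bigr)K_k$$
for an ideal $K_k\subset S_k$, of order $e_k=N\bigl(\delta_k-\sum_{x\in E_k^\Lambda}a_x\bigr)<2N$.
\end{enumerate}
Moreover, whenever $k,k+1\in\Lambda$:
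\begin{enumerate}
\item[(ii)] $K_{k+1}$ and $u^{-e_k}K_kS_k'$ have the same image in $S_{k+1}/(x)$, for each $x\in E_{k+1}^\Lambda$;
\item[(iii)] $e_{k+1}\leq e_k$.
\end{enumerate}
\end{Proposition}

\noindent{\em Proof:} At the first index (i) holds with $K_k=C_k$. Assume (i) at $k$, and consider the transformed presentation of $J_{k+1}$ along $I_k'$. Its coefficient ideal is
\begin{equation}\label{Factor}
C_k'=u^{-N}C_kS_k'=\Bigl(\prod_{x\in E_{k+1}^\Lambda}x^{Na_x}\Bigr)\,u^{-e_k}K_kS_k',
\end{equation}
because $N\sum_{x\in E_k^\Lambda}a_x+e_k-N=Na_u$.

For each $x\in E_{k+1}^\Lambda$ we have $0<a_x<1$, $\ord_xC_k'=Na_x$ and $\ord_xf_A'\geq(b-|A|)a_x$. For $x=u$ this follows from $\ord C_k=N\delta_k$ and (\ref{OrderU}). For the other divisors it follows from (i) and (\ref{Delta}), since the blow up is an isomorphism at their generic points.

By (\ref{ChainEq}) we can apply Lemma \ref{Invariance} with $I=I_k'$ and $\tilde I=I_{k+1}$. It gives (i) at $k+1$, and shows that $x^{-Na_x}C_k'$ and $x^{-Na_x}C_{k+1}$ have the same image in the domain $S_{k+1}/(x)$. Cancelling the powers of the other divisors, which are non-zero in that domain, we get (ii) from (\ref{Factor}).

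Finally, $e_{k+1}$ is at most the order of the image of $K_{k+1}$ in $S_{k+1}/(u)$. By (ii) and Lemma \ref{Near}\,(i), that order is at most $e_k$. \qed

\section{Proof of Theorem \ref{Bound}}\label{ProofBound}

The centers that we find must have normal crossings with all of $E_k$, and not only with $E_k^\Lambda$. We take care of this first.

\begin{Definition}
A chain $(I_k)$ on $\Lambda$ is {\em adapted} to $J$ if there is a set $O$ of boundary components, passing through all the points $\xi_k$ with $k\in\Lambda$, such that for each $k\in\Lambda$:
\begin{enumerate}
\item[(i)] $x^b\in J_k$ for all $x\in O$;
\item[(ii)] $E_k\setminus O$ is transversal to $I_k$.
\end{enumerate}
\end{Definition}

In particular no component in $O$ is created in $\Lambda$. The chain of zero ideals is adapted, with $O=\emptyset$.

\begin{Lemma}\label{Centers}
Let $(I_k)$ be an adapted chain of codimension $n-m$ on $\Lambda$, and suppose that $\xi_k$ is forced, with $k\in\Lambda$. Let $\Gamma\subset E_k^\Lambda$ and $P=I_k+(x:x\in\Gamma)$. If $J_k\subset P^b$, then $|\Gamma|=m$.
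\end{Lemma}

\noindent{\em Proof:} The ideal $P$ is regular, and $\dim R_k/P=m-|\Gamma|$. If $x\in O$, then $x^b\in P$, so $x\in P$. Hence the elements of $E_k$ outside $P$ belong to $E_k\setminus(O\cup\Gamma)$, and are transversal to $P$. The elements of $E_k$ inside $P$ are independent modulo $\m_k^2$, so they extend to a minimal set of generators of $P$. Thus $V(P)$ has normal crossings with $E_k$. Since $\xi_k$ is forced, $P=\m_k$. \qed

\begin{Lemma}\label{OldDivisors}
Suppose that the points of $\Lambda$ are forced, and that $\Lambda$ carries an adapted chain of codimension $t$. Let $\Lambda'\subset\Lambda$ be an interval that carries some chain of codimension greater than $t$. Then $\Lambda'$ is a disjoint union of at most two intervals with the following property. On each of them the points are forced for some pair $(J^*,b)$, and there is a chain of codimension greater than $t$ adapted to $J^*$.
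\end{Lemma}

\noindent{\em Proof:} Let $(I_k)$ be the adapted chain, with its set $O$, and let $(I_k^+)$ be the chain on $\Lambda'$. Call a component {\em old} if it passes through the first point of $\Lambda'$ and is not in $O$. There are finitely many old components, and each passes through the points of an initial segment of $\Lambda'$. Let $\Lambda_1$ be the longest of these segments, belonging to the component $x$, and let $\Lambda_2=\Lambda'\setminus\Lambda_1$. If there is no old component, $\Lambda_1$ is empty.

On $\Lambda_1$ put $J_k^*=J_k+(x^b)$. These ideals are the successive transforms of the first one, and the points remain forced because $J_k\subset J_k^*\subset\m_k^b$. The ideals $I_k+(x)$ form a chain of codimension $t+1$. It is adapted to $J^*$, with the set $O\cup\{x\}$.

For $k\in\Lambda_2$ we have $E_k\setminus O=E_k^{\Lambda'}$, which is transversal to $I_k^+$. So on $\Lambda_2$ the chain $(I_k^+)$ is adapted to $J^*=J$, with the set $O$. \qed

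\medskip
Put $\Psi(0)=1$, and $\Psi(m)=m!\,(5N)^{m-1}$ for $m\geq1$. Theorem \ref{Bound} is the case of the zero chain in the next statement.

\begin{Proposition}\label{Induction}
Suppose that the points of $\Lambda$ are forced, and that $\Lambda$ carries an adapted chain $(I_k)$ of codimension $t=n-m$. Then $\Lambda$ is a disjoint union of at most $\Psi(m)$ straight intervals.
\end{Proposition}

\noindent{\em Proof:} We use induction on $m$, for all pairs of weight $b$ at once.

If $m=0$, then $I_k'$ is the unit ideal, so $\Lambda$ has one element. If $m=1$, transversality gives $|E_k^\Lambda|\leq1$. Moreover $\xi_{k+1}$ is the point of $\Proj(\gr R_k)$ cut out by the initial forms of $n-1$ parameters, so it is rational. Thus $\Lambda$ is straight.

Let $m\geq2$, and choose presentations as in \ref{Choice}. Let $\Lambda^\circ$ be $\Lambda$ without its last element, if it has one.

\medskip
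\noindent{\bf Step 1.} {\em For $k\in\Lambda^\circ$ we have $\delta_k<2$.} Otherwise, by \ref{Transform} and (\ref{ChainEq}), $J_{k+1}\subset(I_{k+1}+(u))^b$. This contradicts Lemma \ref{Centers}, since $m\geq2$.

\medskip
\noindent{\bf Step 2.} {\em The indices with $\delta_k=1$.} By (\ref{ChainEq}), the ideals $J_k+I_k^b\subset R_k$ satisfy (\ref{Compatible}) for the zero chain, with $e=b$. So
$$\tau_k=\tau(J_k+I_k^b,b)$$
is non-decreasing, by Proposition \ref{Enlarge}. We have $\tau_k\geq t$, and by \ref{Presentations} equality holds exactly when $\delta_k>1$.

Hence the indices of $\Lambda^\circ$ with $\delta_k>1$ form an initial segment $\Lambda^>$. The rest of $\Lambda^\circ$ splits into at most $m$ intervals on which $\tau_k$ is constant and greater than $t$. By Proposition \ref{Enlarge}, each of them carries a chain of codimension greater than $t$.

\medskip
\noindent{\bf Step 3.} {\em The indices of $\Lambda^>$ with $e_k>0$.} By Step 1, Proposition \ref{Residual} applies on $\Lambda^>$. It gives ideals $K_k\subset S_k$ whose orders $e_k<2N$ do not increase. On an interval where $e_k$ has a constant value $e>0$, these ideals satisfy (\ref{Compatible}). So $\tau(K_k,e)$ is non-decreasing there, with values in $\{1,\ldots,m\}$.

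Hence the indices with $e_k>0$ split into at most $(2N-1)m$ intervals on which both numbers are constant. By Proposition \ref{Enlarge}, each of them carries a chain of codimension greater than $t$.

\medskip
\noindent{\bf Step 4.} {\em The indices of $\Lambda^>$ with $e_k=0$.} These form a final segment of $\Lambda^>$, on which
$$\delta_k=\sum_{x\in E_k^\Lambda}a_x.$$
Let $k$ be such an index, and let $\Gamma\subset E_k^\Lambda$ satisfy $\sum_{x\in\Gamma}a_x\geq1$. By (\ref{Delta}) and Proposition \ref{Residual}\,(i), every term with $|A|<b$ in the presentation of $J_k$ has $\sum_{x\in\Gamma}B_x\geq b-|A|$. So $J_k\subset(I_k+(x:x\in\Gamma))^b$, and Lemma \ref{Centers} gives $|\Gamma|=m$.

Taking $\Gamma=E_k^\Lambda$, we see that $|E_k^\Lambda|=m$. Taking $\Gamma=E_k^\Lambda\setminus\{x\}$, we see that
$$\delta_k-a_x<1\qquad\text{for every }x\in E_k^\Lambda.$$
Suppose that $k+1\in\Lambda^>$ too. The set $E_{k+1}^\Lambda$ contains the new divisor and has at most $m$ elements. So the strict transform of some $x\in E_k^\Lambda$ misses $\xi_{k+1}$, and
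$$\delta_{k+1}\leq(\delta_k-a_x)+(\delta_k-1)<\delta_k.$$
The integers $N\delta_k$ lie strictly between $N$ and $2N$. So the segment has at most $N-1$ elements.

\medskip
\noindent{\bf Step 5.} {\em Counting.} Steps 2 and 3 produce at most $2Nm$ intervals. By Lemma \ref{OldDivisors} and induction, each is a disjoint union of at most $2\Psi(m-1)$ straight intervals. At most $N$ indices remain, namely those of Step 4 and the last one. Each of them is a straight interval by itself. The total is at most
$$N+4Nm\,\Psi(m-1)\leq5Nm\,\Psi(m-1)=\Psi(m).$$
This proves the proposition, and with it Theorem \ref{Bound}. \qed

\section{Proof of Theorem \ref{Finite}}\label{ProofFinite}

Suppose that all but finitely many of the points are forced. By Theorem \ref{Bound}, after dropping an initial segment and renumbering, we may assume that all the points are forced and that the whole sequence is straight. The new first ring is again excellent. We show that $\xi_k$ is not forced for large $k$.

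\begin{Paragraph}\label{FormalCurve}{\bf The formal curve.}
Let $u\in\m_0$ generate $\m_0R_1$, and complete it to a regular system of parameters $(u,y^{(0)})$ of $R_0$. We construct tuples $y^{(k)}$ in $R_0$ such that $(u,y^{(k)}/u^k)$ is a regular system of parameters of $R_k$.

Suppose that $y^{(k)}$ is given. The element $u$ generates $\m_kR_{k+1}$. For $k\geq1$ this holds because $u$ defines the last exceptional divisor in $R_k$, and by straightness $\xi_{k+1}$ is not on its strict transform. Since $\kappa_{k+1}=\kappa_0$, there is a tuple $c$ in $R_0$ with $y^{(k)}/u^{k+1}\equiv c$ modulo $\m_{k+1}$. Put $y^{(k+1)}=y^{(k)}-cu^{k+1}$.

The tuples $y^{(k)}$ converge to a tuple $y$ in $\widehat R_0$, and $(u,y/u^k)$ is a regular system of parameters of $\widehat R_k$ for every $k$. So the sequence follows the regular formal curve defined by $\q=(y)$.

Take a monomial expansion of $f\in J_0$ in $\widehat R_0$, with monomials $u^ly^B$. In $\widehat R_k$ these become the pairwise distinct monomials $u^{l+k|B|}(y/u^k)^B$. Since $u^{kb}$ divides $f$ in $R_k$, we get $l+k|B|\geq kb$ for all $k$. Hence $|B|\geq b$, that is,
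\begin{equation}\label{OnCurve}
J_0\subset\q^b.
\end{equation}
The same argument with weight $1$ shows that a component of $E_0$ passing through all the $\xi_k$ has its equation in $\q$.
\end{Paragraph}

\begin{Paragraph}{\bf An algebraic center.}
Let $\p=\q\cap R_0$, of height $h$, and note that $u\notin\p$. By excellence, $(R_0)_\p\to(\widehat R_0)_\q$ is flat with regular closed fiber. So a regular system of parameters $g_1,\ldots,g_h\in\p$ of $(R_0)_\p$ is part of one of $(\widehat R_0)_\q$. In particular orders are preserved, and by (\ref{OnCurve}) the order of $J_0$ at $\p$ is at least $b$.

The $g_i$ are linearly independent in $\q/\q^2$, which is a free module over the discrete valuation ring $\widehat R_0/\q$. By the theorem on elementary divisors, after invertible linear changes of the $g_i$ and of the $y_j$ over $\widehat R_0$, we may assume that
$$g_i\equiv u^{l_i}y_i\pmod{\q^2},\qquad i=1,\ldots,h.$$
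Let $k\geq1$ exceed all the $l_i$. Then $g_i=u^{l_i+k}\tilde g_i$ in $\widehat R_k$, with $\tilde g_i\equiv y_i/u^k$ modulo $u$.

Put $P=(y/u^k)\widehat R_k\cap R_k$. This prime lies over $\p$ and does not contain $u$. So $(R_k)_P=(R_0)_\p$, the height of $P$ is $h$, and $J_k$ has order at least $b$ at $P$. By flatness, $P\widehat R_k$ has height $h$ and $u$ is not a zero divisor modulo it. It therefore contains the regular ideal $(\tilde g_1,\ldots,\tilde g_h)$, which is prime of height $h$, and the two ideals are equal. Thus $P\neq\m_k$ is regular, $u$ is transversal to it, and $J_k\subset P^b$.

For large $k$, every component of $E_k$ other than $u$ comes from a component of $E_0$ that passes through all the points. By \ref{FormalCurve} its equation lies in $P$. So $V(P)$ has normal crossings with $E_k$, and $\xi_k$ is not forced. This contradiction proves Theorem \ref{Finite}. \qed
\end{Paragraph}

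\part{Applications}\label{Applications}

\section{The Hilbert--Samuel function and isolated singularities}

\begin{Paragraph}\label{Facts}{\bf Two classical facts.}
Let $X$ be a variety over a perfect field. The {\em Hilbert--Samuel stratum} of a closed point is the set of closed points with the same Hilbert--Samuel function. We use the following results.

(1) The Hilbert--Samuel function is upper semicontinuous on closed points, and does not increase when a closed point is blown up \cite{Be}, \cite{Si}. A non-increasing sequence of Hilbert--Samuel functions is eventually constant \cite[\S1]{CJS}.

(2) Let $\xi$ be a closed point where this function is maximal. An \'etale neighborhood of $\xi$ embeds in a smooth scheme carrying a pair $(J,b)$ whose singular locus is the maximal stratum. This equality is preserved by blow ups at smooth centers in that stratum, as long as the maximum does not drop (\cite{H77}; see also \cite[\S9]{BGV}).
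\end{Paragraph}

\begin{Theorem}\label{HS}
Let $X=X_0\leftarrow X_1\leftarrow\cdots$ be an infinite sequence of blow ups at closed points $\xi_k\in X_k$, with $\xi_{k+1}$ over $\xi_k$.
\begin{enumerate}
\item[(i)] If $X$ is a variety over a perfect field, then for infinitely many $k$ the point $\xi_k$ is not isolated in its Hilbert--Samuel stratum.
\item[(ii)] Let $X$ be a hypersurface in an excellent regular scheme, and let $\xi_0$ have perfect residue field. Then for infinitely many $k$, the scheme $X_k$ is equimultiple along a germ of a regular subscheme of positive dimension through $\xi_k$.
\end{enumerate}
In both cases, the $\xi_k$ cannot all be isolated singular points.
\end{Theorem}

\noindent{\em Proof:} (i) By \ref{Facts}\,(1) we may drop an initial segment and shrink $X$, so that the Hilbert--Samuel function is maximal at $\xi_0$ and is the same at all the $\xi_k$. Pass to the \'etale neighborhood of \ref{Facts}\,(2), and lift the points $\xi_k$ compatibly. This affects neither the Hilbert--Samuel functions nor the property of being isolated. If $\xi_k$ is isolated in its stratum, then it is isolated in $\Sing(J_k,b)$, hence forced. By Theorem \ref{Finite} this fails for infinitely many $k$.

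(ii) We may assume that the multiplicity has the same value $b$ at all the $\xi_k$. Then the ideals of the $X_k$ are the transforms of the pair $(I(X),b)$, and Theorem \ref{Finite} applies.

For the last claim, note that regularity is detected by the Hilbert--Samuel function, and for hypersurfaces by the multiplicity. \qed

\begin{Corollary}\label{Global}
Let $X_0$ be a variety over a perfect field, and let $X_{k+1}$ be the blow up of $X_k$ at all its isolated singular points. Then for some $k$ the singular locus of $X_k$ has no isolated points. In particular, if all the $X_k$ have only isolated singularities, this process resolves $X_0$ in finitely many steps.
\end{Corollary}

\noindent{\em Proof:} Each $X_k$ has finitely many isolated singular points. Every isolated singular point of $X_{k+1}$ lies over one of them, because the blow up is an isomorphism elsewhere. If the process did not stop, K\"onig's lemma would give an infinite sequence of isolated singular points, each over the previous one. This contradicts Theorem \ref{HS}. \qed

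\section{On the scope of the theorems}

\begin{Example}
The centers in Theorem \ref{Finite} cannot be required to have dimension greater than one. For $n\geq2$, the pair $(\langle x_1\cdots x_n\rangle,n-1)$ reappears at the origin of every chart of the blow up at the origin. Its singular locus is the union of the coordinate axes.
\end{Example}

\begin{Example}
The length of a forced sequence is not bounded in terms of $n$ and $b$. The pair $(\langle z^2+y^{2L+1}\rangle,2)$ has a straight forced sequence of $L$ points.

The number of straight intervals does grow with $b$. For positive integers $\alpha,\beta$ with $\alpha+\beta\leq b$, the origin is the only singular point of $(\langle x^{b-\alpha}y^{b-\beta}\rangle,b)$. Blowing it up replaces one of $\alpha,\beta$ by $\alpha+\beta$. Starting from $\alpha=\beta=1$ and alternating the charts, we run through the Fibonacci numbers. This gives a forced sequence whose length grows like $\log b$, and in which no straight interval has more than two elements.
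\end{Example}

\begin{Paragraph}\label{Inseparable}{\bf Inseparable residue field extensions.}
Theorem \ref{Finite} can be applied to any tail of a sequence. So an infinite forced sequence on an excellent regular scheme must involve infinitely many inseparable residue field extensions. For a variety over a perfect field, this can only happen over a non-closed point.

Our proof does not cover that case, because Lemma \ref{Near}\,(ii) fails. Let $\kappa$ have characteristic $p$, let $\lambda\in\kappa\setminus\kappa^p$, and consider $Z^p+\lambda Y^p\in\kappa[Z,Y,X_1,X_2]$, for which $\tau=2$. Take the point $Z=Y=X_2^p-\lambda X_1^p=0$, and put $z=Z/X_1$, $y=Y/X_1$ and $v=X_2/X_1$. Then
$$z^p+\lambda y^p=(z+vy)^p+(\lambda-v^p)y^p,$$
and $\lambda-v^p$ is a regular parameter. So the order is still $p$, but $\tau$ has dropped to $1$. Whether this can happen infinitely often in a forced sequence remains open.
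\end{Paragraph}

\begin{thebibliography}{99}

\bibitem{Be} B. M. Bennett, {\em On the characteristic functions of a local ring}, Ann. of Math. {\bf 91} (1970), 25--87.

\bibitem{BM} E. Bierstone and P. Milman, {\em Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. {\bf 128} (1997), 207--302.

\bibitem{BGV} A. Bravo, M. L. Garcia-Escamilla and O. E. Villamayor U., {\em On Rees algebras and invariants for singularities over perfect fields}, arXiv:1107.1797.

\bibitem{BrV} A. Bravo and O. E. Villamayor U., {\em Singularities in positive characteristic, stratification and simplification of the singular locus}, Adv. Math. {\bf 224} (2010), 1349--1418.

\bibitem{CJS} V. Cossart, U. Jannsen and S. Saito, {\em Canonical embedded and non-embedded resolution of singularities for excellent two-dimensional schemes}, arXiv:0905.2191 (version of February 2013).

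\bibitem{CP} V. Cossart and O. Piltant, {\em Resolution of singularities of arithmetical threefolds}, J. Algebra {\bf 529} (2019), 268--535.

\bibitem{Cu} S. D. Cutkosky, {\em Resolution of singularities for 3-folds in positive characteristic}, Amer. J. Math. {\bf 131} (2009), 59--127.

\bibitem{HP} H. Hauser and S. Perlega, {\em Cycles of singularities appearing in the resolution problem in positive characteristic}, J. Algebraic Geom. {\bf 28} (2019), 391--403; arXiv:1802.05010.

\bibitem{HP2} H. Hauser and S. Perlega, {\em Characterizing the increase of the residual order under blowup in positive characteristic}, Publ. Res. Inst. Math. Sci. {\bf 55} (2019), 835--857; arXiv:1906.09593.

\bibitem{H64} H. Hironaka, {\em Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. {\bf 79} (1964), 109--326.

\bibitem{H67} H. Hironaka, {\em Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. {\bf 7} (1967), 251--293.

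\bibitem{H77} H. Hironaka, {\em Idealistic exponents of singularity}, in: Algebraic Geometry (J. J. Sylvester Sympos., Baltimore, 1976), Johns Hopkins Univ. Press, 1977, 52--125.

\bibitem{Hu} Y. Hu, {\em Resolution of singularities in arbitrary characteristic}, preprint, arXiv:2203.03842.

\bibitem{Moh} T. T. Moh, {\em On a stability theorem for local uniformization in characteristic $p$}, Publ. Res. Inst. Math. Sci. {\bf 23} (1987), 965--973.

\bibitem{Na} R. Narasimhan, {\em Hyperplanarity of the equimultiple locus}, Proc. Amer. Math. Soc. {\bf 87} (1983), 403--408.

\bibitem{Si} B. Singh, {\em Effect of a permissible blowing-up on the local Hilbert functions}, Invent. Math. {\bf 26} (1974), 201--212.

\bibitem{Ti} C. Tian, {\em Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent}, preprint, arXiv:2608.20066.

\bibitem{Vi} O. E. Villamayor U., {\em Constructiveness of Hironaka's resolution}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 22} (1989), 1--32.

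\end{thebibliography}

\end{document}
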